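\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\wid}{\operatorname{wd}}
\newcommand{\Area}{\operatorname{Area}}

\title[The Speed of Sublinear Diffusion]{On the Speed of Sublinear Diffusion for Torus Homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a square root law for torus homeomorphisms isotopic to the identity. If the rotation set has empty interior, then for every $n$ there is a direction in which the displacements up to time $n$ spread by only $o(\sqrt n)$. No hypothesis is made on fixed points, recurrence or regularity, and the rate is optimal, even among area-preserving pseudo-rotations. As a consequence, a non-degenerate central limit theorem for the displacement forces non-contractible periodic orbits and positive entropy. We also show that, when the rotation set has empty interior, the displacements fill an area of at most $n^{1+o(1)}$, and they cannot grow like a power of $n$ in both principal directions.
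\end{abstract}

\section{Introduction}

This paper is about how fast the orbits of a torus homeomorphism can spread in the plane before non-contractible periodic orbits are forced to appear.

Let $\mathcal H$ be the group of homeomorphisms of $\R^2$ commuting with the integer translations. Its elements are the lifts of the homeomorphisms of $\T^2=\R^2/\Z^2$ isotopic to the identity. For $F\in\mathcal H$, write $\Delta_n(z)=F^n(z)-z$, and let $K_n$ be the convex hull of $\Delta_n(\R^2)$. The sets $K_n/n$ converge to a compact convex set $\rho=\rho(F)$, the rotation set of Misiurewicz and Ziemian~\cite{MZ}. When $\rho$ is a point, $F$ is called a \emph{pseudo-rotation}. A central problem of rotation theory is to estimate the \emph{deviations}, that is, the discrepancy between $K_n$ and $n\rho$.

Most of what is known says that deviations are bounded when $\rho$ is large. If $\rho$ has interior, this was proved by D\'avalos~\cite{Dav} for rational polygons, by Addas-Zanata~\cite{AZ} for $C^{1+\varepsilon}$ diffeomorphisms, and by Le Calvez and Tal~\cite{LCT} in general. If $\rho$ is a non-degenerate segment, the perpendicular deviations are bounded when the segment contains a rational point~\cite{GKT,Dav,ST} and when the map is minimal~\cite{Koc}. Liu and Tal~\cite{LT} proved that, if the fixed point set lies in a disk and there are no non-contractible periodic orbits, then the non-wandering points of the lift have uniformly bounded orbits. They also described the unbounded motion that remains possible for area-preserving maps of this kind with a contractible periodic point.

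For pseudo-rotations, boundedness can fail in every direction at once. This is known as \emph{sublinear diffusion}. Examples were given by J\"ager~\cite{Jag} and by Kocsard and Koropecki~\cite{KK}. An example of Koropecki and Tal~\cite{KT}, with $\rho=\{(0,0)\}$, shows that the hypothesis on fixed points in~\cite{LT} is needed. Guih\'eneuf and Militon~\cite{GM} and Einabadi~\cite{Ein} studied the limit shapes of sublinear diffusion, and~\cite{CWZ} gives smooth examples with any prescribed deviation exponent in $(0,1/2)$. As far as we know, the only general bound on its speed was the estimate $o(n)$ that comes with the definition. We will see that this estimate is far from the truth, and we will find the optimal one.

For a bounded set $X$ and a linear form $u$, put $|X|_u=\sup u(X)-\inf u(X)$. Define the \emph{spread} along $u$ up to time $n$, and its two extreme values, by
\begin{equation}
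s_n(u)=\max_{0\le j\le n}|K_j|_u,\qquad a_n=\min_{\|u\|=1}s_n(u),\qquad b_n=\max_{\|u\|=1}s_n(u).
\end{equation}
For a pseudo-rotation with rotation vector $r$, the number $s_n(u)$ agrees up to a factor $2$ with the maximum of $|u(F^j(z)-z-jr)|$ over all $z$ and all $j\le n$. So $a_n$ measures the deviations in the best direction, and $b_n$ in the worst. We also write
\[
L=\max\{1,b_1\},\qquad \wid(\rho)=\min_{\|u\|=1}|\rho|_u .
\]
Thus $\wid(\rho)=0$ exactly when $\rho$ has empty interior.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for every $F\in\mathcal H$ and every $n\ge1$,
\begin{equation}\label{maineq}
n\wid(\rho)\le a_n\le C\big(n\wid(\rho)+L\sqrt n\big).
\end{equation}
Moreover, if $\rho$ has empty interior, then $a_n=o(\sqrt n)$.
\end{theorem}

Since $C$ does not depend on $F$, this is also a finite time criterion for chaos: if $a_n>CL\sqrt n$ for a single $n$, then $\rho$ has interior. The rate cannot be improved.

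\begin{theorem}\label{sharp}
For every sequence of positive numbers $\varepsilon_n\to0$, there is an area-preserving pseudo-rotation such that, for infinitely many $n$, the set $K_n$ contains the disk of radius $\varepsilon_n\sqrt n$ centered at $n\rho$.
\end{theorem}

The threshold is the scale of ordinary diffusion, and ordinary diffusion falls on the chaotic side of it.

\begin{coro}\label{clt}
Let $F\in\mathcal H$ be a lift of $f$, and let $\mu$ be any Borel probability measure on $\T^2$. Assume there are integers $n_i\to\infty$, vectors $c_i$ and numbers $\sigma_i\ge\sqrt{n_i}$ such that the laws of $(\Delta_{n_i}-c_i)/\sigma_i$ under $\mu$ converge weakly to a probability measure which is not supported on a line. Then $\rho$ has interior. In particular, $f$ has positive topological entropy and non-contractible periodic orbits of arbitrarily large period.
\end{coro}

This should be compared with the smooth zero entropy systems in higher dimension that satisfy central limit theorems~\cite{DDKN}.

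The examples of Theorem~\ref{sharp} are only shown to come close to $\sqrt n$ along a sparse sequence of times. Our last theorem shows that such irregularity is unavoidable, and that fast diffusion in one direction is paid for in the other.

\begin{theorem}\label{growth}
Assume that $\rho$ has empty interior.
\begin{enumerate}
\item For an absolute constant $C$ and all $n\ge2$, we have $a_nb_n\le L^2n\exp(C\sqrt{\log n})$.
\item If $\log(1+a_n)/\log n$ and $\log(1+b_n)/\log n$ both converge, then the first limit is $0$.
\item If $b_n\le\kappa a_n$ for some $\kappa$ and all large $n$, then there is $C'$ such that $b_n\le\exp(C'\sqrt{\log n})$ for all large $n$.
\end{enumerate}
\end{theorem}

By item (3), diffusion with comparable speeds in all directions is either linear or slower than every power of $n$. For the segments treated in the works cited above, those works give more than our theorems do; our main concern is with pseudo-rotations. We do not know whether the exponential factor in item (1) can be removed, or whether Theorem~\ref{sharp} has a smooth version.

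The proofs are elementary and do not use forcing theory. When the horizontal deviations are large, an almost invariant vertical line has to be very wide, so two such lines interlock like combs. The strip between them is crossed by short vertical segments at many different horizontal positions. If $F^m$ has small horizontal spread, it cannot move one of these segments onto a distant one, so it twists the strip by a bounded amount. In this way a horizontal spread of size $R$ slows the vertical motion down to a speed of order $1/R$. The precise statement is Proposition~\ref{twist}.

Several ingredients have earlier sources. Almost invariant curves for pseudo-rotations appear in the work of Kwapisz~\cite{Kwa} and of B\'eguin, Crovisier, Le Roux and Patou~\cite{BCLP}. Sets attached to one end of the plane are a common tool for bounding deviations, see for instance~\cite{GKT,Koc}. Our way of measuring twist is modeled on the annular projections of Masur and Minsky~\cite{MM} and on Behrstock's contraction estimates~\cite{Beh}; the link between curve graphs and rotation sets is due to~\cite{BHMMW}. The examples use the Anosov--Katok method~\cite{AK}, with shears as in~\cite{KK}.

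Section 2 collects notation and preliminary lemmas. In Section 3 we prove Theorem~\ref{main}, Corollary~\ref{clt} and Theorem~\ref{growth}, assuming Proposition~\ref{twist}. That proposition is proved in Section 4, which does not depend on Section 3. Section 5 contains the proof of Theorem~\ref{sharp}.

\section{Generalities and Rotation Set Theory}

\subsection{Displacements and Rotation Sets}
We denote by $x,y$ the coordinates of $\R^2$, by $e_1,e_2$ the canonical basis and by $\|\cdot\|$ the Euclidean norm. Let $Z_n$ be the convex hull of $\bigcup_{j\le n}(K_j-K_j)$. It is a symmetric compact convex set with support function $s_n$, inradius $a_n$ and circumradius $b_n$. In particular,
\begin{equation}\label{area}
2a_nb_n\le\Area(Z_n)\le4a_nb_n .
\end{equation}
The sets $Z_n$ increase with $n$. Since $K_{i+j}\subset K_i+K_j$, we have $s_{i+j}\le s_i+s_j$. Hence $Z_{\lambda m}\subset\lambda Z_m$ for positive integers $\lambda$, $b_n\le Ln$, and $a_n,b_n$ increase by at most $L$ at each step.

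\begin{lemma}[See~\cite{MZ}]\label{MZ1}
For $F\in\mathcal H$, the set $\rho$ is non-empty, compact and convex, and it is invariant under conjugacy in $\mathcal H$. We have $n\rho\subset K_n$ for all $n$, and $K_n/n\to\rho$ in the Hausdorff metric.
\end{lemma}

\begin{lemma}[Lemma 3.3 of~\cite{MZ}]\label{MZ2}
For $G\in\mathcal H$, every point of the convex hull of $G([0,1]^2)$ is within distance $\sqrt2$ of $G([0,1]^2)$.
\end{lemma}

It follows that \emph{every $w\in K_n$ is within distance $3$ of some $\Delta_n(z)$}. Indeed, $w+z'$ lies in the convex hull of $F^n([0,1]^2)$ for some $z'\in[0,1]^2$. So it is within $\sqrt2$ of $F^n(z)$ for some $z\in[0,1]^2$, and $\|z-z'\|\le\sqrt2$.

\begin{lemma}[See~\cite{Fra} and~\cite{LM}]\label{chaos}
If $\rho$ has interior, then the torus map has positive topological entropy, and every interior vector $(p_1/q,p_2/q)$, written in irreducible form, is the rotation vector of a periodic orbit of period $q$.
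\end{lemma}

\subsection{Arcs and Periodic Lines}
We call $|X|_x$ the \emph{width} and $|X|_y$ the \emph{height} of a set $X$. Paths are identified with their images.

\begin{lemma}\label{cross}
Let $A,B$ be paths with $|A|_y\ge|B|_y+1$. If $x(A)\subset x(B)$, then $A$ meets $B+ie_2$ for some $i\in\Z$. If $|B|_x\ge|A|_x+1$, then $A$ meets some integer translate of $B$.
\end{lemma}

\begin{proof}
After translating $B$, we have $x(A)\subset x(B)$ and $y(B)\subset y(A)$. In the rectangle $x(B)\times y(A)$, the path $A$ joins the top to the bottom and $B$ joins the left side to the right side.
\end{proof}

A \emph{periodic line} is a properly embedded line $c\subset\R^2$ with $c+e_2=c$. It has a left side and a right side. A \emph{period} of $c$ is a subarc joining some $z$ to $z+e_2$. We say that $c$ is \emph{simple} if it is disjoint from $c+ie_1$ for all integers $i\neq0$.

\begin{lemma}\label{straight}
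Let $c$ be a simple periodic line whose periods have height at most $V$. Then there is $H\in\mathcal H$ with $H(c)=\{x=0\}$ and $|y\circ H-y|\le6V$.
\end{lemma}

\begin{proof}
Note that $V\ge1$. Let $N$ be the closed strip between $c$ and $c+e_1$, and let $\tau$ be a shortest segment of $\{y=0\}$ joining these two lines. The closed disk $Q\subset N$ between $\tau$ and $\tau+e_2$ lies in $\{|y|\le V\}$, because its boundary does. By the Schoenflies theorem, there is a homeomorphism $(\xi,\eta):N\to[0,1]\times\R$, commuting with the translation by $e_2$, which sends $Q$ to the unit square and $c$ to $\{0\}\times\R$. Then $|\eta-y|\le V+1$.

Define $\theta:\R\to\R$ by $\theta(\eta(z+e_1))=\eta(z)$ for $z\in c$. This is an increasing homeomorphism with $\theta(t+1)=\theta(t)+1$ and $|\theta(t)-t|\le2V+2$. On $N$, set $H=(\xi,(1-\xi)\eta+\xi\,\theta(\eta))$. Then $H(z+e_1)=H(z)+e_1$ for $z\in c$. So $H$ extends to an element of $\mathcal H$, and $|y\circ H-y|\le3V+3$.
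\end{proof}

\section{Spreading in Two Directions and Non-contractible Periodic Orbits}

All our upper bounds come from the next proposition. It says that if $Z_n$ is much larger than $Z_k$, then in some direction a definite fraction of the spread at time $k$ was already present at a time of order $n/a_k$.

\begin{prop}\label{key}
There is an absolute constant $C_0\ge4$ with the following property. Let $F\in\mathcal H$ and $1\le k\le n$, and assume that
\[
a_k\ge C_0,\qquad n\wid(\rho)\le a_k/C_0,\qquad Z_n\not\subset C_0Z_k .
\]
Then there are a linear form $u$ with $\|u\|=1$ and an integer $1\le m\le1+C_0n/a_k$ such that
\begin{equation}\label{keyeq}
s_m(u)-m|\rho|_u\ge s_k(u)/C_0 .
\end{equation}
\end{prop}

We first derive its consequences, and prove it in Subsection~\ref{keyproof}.

\subsection{Proof of Theorem~\ref{main} using Proposition~\ref{key}}

\begin{proof}[Proof of Theorem~\ref{main}]
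The left inequality in~\eqref{maineq} holds because $n\rho\subset K_n$.

Suppose that $a_n\ge4C_0L$, and let $k$ be the least integer with $a_k\ge a_n/(4C_0)$. Then $1\le k\le n$ and $a_k\le a_n/(4C_0)+L\le a_n/(2C_0)$. Hence $Z_n\not\subset C_0Z_k$. We use this choice of $k$ twice.

Assume first that $a_n\ge16C_0^2(n\wid(\rho)+L\sqrt n)$. Then $a_k\ge4C_0(n\wid(\rho)+L\sqrt n)$, so Proposition~\ref{key} applies. It gives
\[
4L\sqrt n\le a_k/C_0\le s_m(u)\le Lm\le L+C_0Ln/a_k\le L+\sqrt n/4,
\]
which is false. This proves~\eqref{maineq}.

Assume now that $\wid(\rho)=0$ and that $a_n\ge\varepsilon\sqrt n$ for some $\varepsilon>0$ and infinitely many $n$. Put
\[
d_m=\max_{j\le m}\ \max_{\|u\|=1}\big(|K_j|_u-j|\rho|_u\big).
\]
This sequence is non-decreasing, and $d_m=o(m)$ by Lemma~\ref{MZ1}. For large $n$ in the given subsequence, $a_k\ge\varepsilon\sqrt n/(4C_0)$. Proposition~\ref{key} then provides $m=O(\sqrt n)$ such that
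\[
\varepsilon\sqrt n/(4C_0^2)\le s_m(u)-m|\rho|_u\le d_m=o(\sqrt n),
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{clt}]
The support of the limit measure contains three points which are not collinear. For large $i$, the set $(K_{n_i}-c_i)/\sigma_i$ contains points close to each of them. So $a_{n_i}\ge\varepsilon\sqrt{n_i}$ for some $\varepsilon>0$ and all large $i$. By Theorem~\ref{main}, $\rho$ has interior, and the rest is Lemma~\ref{chaos}.
\end{proof}

\subsection{Proof of Theorem~\ref{growth} using Proposition~\ref{key}}
In this subsection $\rho$ has empty interior, so the second hypothesis of Proposition~\ref{key} always holds.

\begin{lemma}\label{arealemma}
Let $m,\lambda$ be positive integers with $a_m>C_0\lambda$. Then
\[
\Area(Z_{\lambda m})\le C_2\lambda\Area(Z_m),\qquad\text{where }C_2=3(C_0+2)^2 .
\]
\end{lemma}

\begin{proof}
Put $n=\lambda m$ and $D=(C_0+2)^2$. We claim that $Z_n$ does not contain $DZ_m$. Otherwise, let $k$ be the least integer with $Z_k\supset(C_0+1)Z_m$, so that $m<k\le n$. Some form $u_1$ satisfies $s_{k-1}(u_1)<(C_0+1)s_m(u_1)$, and hence $s_k(u_1)<(C_0+2)s_m(u_1)$. Thus $s_n(u_1)>C_0s_k(u_1)$, and $Z_n\not\subset C_0Z_k$. Proposition~\ref{key} gives a unit form $u$ and an integer $m'\le1+C_0\lambda m/a_k<1+m$ with $s_{m'}(u)\ge s_k(u)/C_0>s_m(u)$. This is impossible, because $m'\le m$.

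So $s_n(u)<Ds_m(u)$ for some form $u$, while $Z_n\subset\lambda Z_m$. By John's theorem, we may choose linear coordinates in which $Z_m$ contains the unit disk and lies in the disk of radius $\sqrt2$. Then $Z_n$ lies in a rectangle with sides $2\sqrt2D$ and $2\sqrt2\lambda$. Its area is therefore at most $8D\lambda\le3D\lambda\Area(Z_m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{growth}]
(1) Let $\lambda=\lceil\exp\sqrt{\log n}\,\rceil$. If $a_n\le C_0\lambda$, then $a_nb_n\le C_0\lambda Ln$ and we are done. Otherwise let $m\le n$ be the least integer with $a_m>C_0\lambda$. By~\eqref{area}, $\Area(Z_m)\le4(C_0\lambda+L)Lm$. Let $i\ge0$ be the least integer with $\lambda^im\ge n$. Then $\lambda^im\le\lambda n$ and $i\le\sqrt{\log n}+1$. Applying Lemma~\ref{arealemma} $i$ times, we obtain
\[
2a_nb_n\le\Area(Z_n)\le(C_2\lambda)^i\Area(Z_m)\le8C_0C_2^{\,i}\lambda^2L^2n,
\]
which implies the stated bound.

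(2) Suppose that $a_n=n^{\beta+o(1)}$ and $b_n=n^{\beta'+o(1)}$ with $0<\beta\le\beta'\le1$. For large $k$, put
\[
m=\lceil k^{1-\beta/3}\rceil,\qquad j=\lceil k^{1-\beta/6}\rceil,\qquad n=\lceil k^{1+\beta/2}\rceil .
\]
Then $b_n>C_0b_k$ and $1+C_0n/a_k\le m$. Proposition~\ref{key} gives a unit form $u$ with $s_k(u)\le C_0\theta$, where $\theta=s_m(u)\le b_m$. Choose $z\in Z_j$ with $\|z\|=b_j$, and $z'\in Z_m$ with $u(z')=\theta$. Since $|u(z)|\le C_0\theta\le C_0b_m$, a computation in orthonormal coordinates, one of which is $u$, gives
\[
|\det(z,z')|\ge\theta(b_j-C_0b_m)-C_0\theta b_m\ge\theta b_j/2 .
\]
Both vectors lie in $Z_j$, so $|\det(z,z')|\le2a_jb_j$. Therefore $a_k\le C_0\theta\le4C_0a_j$, which is false for large $k$.

(3) We may assume that $b_n\to\infty$. Let $N(t)$ be the least $n$ with $b_n\ge t$. For large $t$, take $k=N(t)$ and $n=N(3C_0t)$. Then $t\le b_k\le2t$, $a_k\ge t/\kappa$ and $Z_n\not\subset C_0Z_k$. Proposition~\ref{key} gives $m\le1+C_0\kappa n/t$ with $b_m\ge t/(C_0\kappa)$. Writing $t'=t/(C_0\kappa)$ and $\lambda=3C_0^2\kappa$, we conclude that
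\[
N(\lambda t')\ge t'(N(t')-1)\ge t'N(t')/2
\]
for all large $t'$. By iteration, $\log N(\lambda^it_0)\ge\frac12i(i-1)\log\lambda$ for a fixed large $t_0$ and all $i$. So there is $\varepsilon>0$ such that $\log N(t)\ge\varepsilon(\log t)^2$ for large $t$. Since $n\ge N(b_n)$, the result follows.
\end{proof}

\subsection{Proving Proposition~\ref{key}}\label{keyproof}
The plan is to pass to a finite cover of the torus, adapted to $Z_k$, in which Proposition~\ref{twist} applies. Let $C_1$ be the constant of that proposition, and put
\[
\Lambda=8C_1,\qquad M=1000C_1^2,\qquad\delta=1/(20C_1),\qquad C_0=M\Lambda/\delta .
\]
Let $\|\cdot\|_k$ be the norm whose unit ball is $Z_k$. Its dual norm is $s_k$, and $\|v\|_k\le\|v\|/a_k$ for all $v$.

\begin{lemma}\label{vector}
Under the hypotheses of Proposition~\ref{key}, there are integers $j\le n'$, a point $r\in\rho$ and a vector $w\in K_j-jr$ such that:
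\begin{enumerate}
\item $\max\{k,4\}\le n'\le2\Lambda n/\delta$ and $\|w\|_k=\Lambda$;
\item every vector of $n'(\rho-\rho)$ is within $\|\cdot\|_k$-distance $\delta$ of the segment $[-3w,3w]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p$ be the diameter of $\rho$ for the norm $\|\cdot\|_k$. Note that $kp\le1$.

\noindent\textbf{Case (1)}: $np\le\delta$. Take $n'=n$ and any $r\in\rho$. Item (2) is clear, and $n>C_0$ because $Z_n\subset nZ_k$. Since $Z_n\not\subset2\Lambda Z_k$, some $K_j$ with $j\le n$ contains a point at $\|\cdot\|_k$-distance more than $\Lambda$ from $jr$. As $K_j$ is convex and contains $jr$, we find $w$.

\noindent\textbf{Case (2)}: $np>\delta$. Take $j=n'=\lceil\Lambda/p\rceil$, so that $\Lambda k\le n'\le2\Lambda n/\delta$. Choose $r,r'\in\rho$ with $\|r'-r\|_k=p$. Put $v_0=n'(r'-r)$ and $w=\Lambda v_0/\|v_0\|_k$. Then $\Lambda\le\|v_0\|_k\le\Lambda+1$ and $w\in n'\rho-n'r\subset K_j-jr$.

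The set $\rho-\rho$ lies within Euclidean distance $\wid(\rho)$ of a line through the origin. So every $v\in n'(\rho-\rho)$ has a point $\bar v$ on this line with
\[
\|v-\bar v\|_k\le n'\wid(\rho)/a_k\le2\Lambda/(\delta C_0)\le\delta/3 .
\]
Since $\|v\|_k\le\|v_0\|_k$, we have $\bar v=t\bar v_0$ with $|t|\le2$. Hence $\|v-tv_0\|_k\le\delta$, and $tv_0\in[-3w,3w]$.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{key}]
Put $\omega=w/\Lambda$. Choose a form $\eta$ with $\eta(\omega)=s_k(\eta)=1$, and a vector $\omega'\in\ker\eta$ with $\|\omega'\|_k=1$. Let $(\xi,\eta)$ be the basis dual to $(\omega',\omega)$. Then $s_k(\xi)\le2$.

Let $e$ and $e'$ be integer vectors within Euclidean distance $1$ of $(M/a_k)\omega$ and $\omega'/(2C_1)$, respectively. Define a linear map $T$ by $T\omega=(a_k/M)e$ and $T\omega'=2C_1e'$. As $a_k\ge2C_1M$, it moves each of $\omega,\omega'$ by at most $1/M$ in the norm $\|\cdot\|_k$. In the associated operator norm, $T-\mathrm{Id}$ is thus at most $3/M$, and $T^{-1}-\mathrm{Id}$ is at most $6/M$. The basis dual to $(e',e)$ is
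\[
\bar x=2C_1\,\xi\circ T^{-1},\qquad\bar y=(a_k/M)\,\eta\circ T^{-1},
\]
and it satisfies
\[
C_1\le s_k(\bar x)\le5C_1,\qquad s_k(\bar y)\le\frac{2a_k}M,\qquad|\bar x(w)|\le\frac14,\qquad\bar y(w)\ge\frac{4C_1a_k}M .
\]
Item (2) of Lemma~\ref{vector} gives $n'|\rho|_{\bar x}\le3/4+5C_1\delta=1$.

Since $F$ commutes with the translations by $e'$ and $e$, its conjugate by the linear map $(\bar x,\bar y)$ belongs to $\mathcal H$. The sets $K_j$ and $\rho$ are transformed by the same linear map. Let $m=\lfloor Mn'/(2a_k)\rfloor+1$. If $s_m(\bar x)\le1$, then Proposition~\ref{twist}, applied to this conjugate with $n'$ in place of $n$, yields
\[
4a_k/M\le n'/m+2a_k/M,
\]
contrary to the choice of $m$. So $s_m(\bar x)>1$. On the other hand,
\[
m|\rho|_{\bar x}\le m/n'\le M/(2a_k)+1/4\le1/2 .
\]
Therefore $s_m(\bar x)-m|\rho|_{\bar x}>1/2\ge s_k(\bar x)/(10C_1)$. Since $m\le1+C_0n/a_k$, the form $u=\bar x/\|\bar x\|$ is as required.
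\end{proof}

\section{Large Deviations and Slow Twisting}

This section contains the topological part of the argument.

\begin{prop}\label{twist}
Let $C_1=10^5$. Let $F\in\mathcal H$ and $r\in\rho$, and let $m,k,n$ be positive integers with $k\le n$ and
\[
s_m(x)\le1,\qquad s_k(x)\ge C_1,\qquad n|\rho|_x\le1 .
\]
Then, for $0\le j\le n$, every $w\in K_j-jr$ with $|x(w)|\le1$ satisfies
\[
|y(w)|\le C_1\big(n/m+s_k(y)\big).
\]
\end{prop}

Throughout the section we assume these hypotheses. Note that $m<k\le n$. We write $\alpha=x(r)$ and $x_j=x-j\alpha$. Since $jr\in K_j$, we have
\begin{equation}\label{drift}
|x\circ\Delta_j-j\alpha|\le s_j(x).
\end{equation}

\subsection{An Almost Invariant Coordinate}

\begin{lemma}\label{coordinate}
There is $H\in\mathcal H$ such that the function $U=x\circ H$ satisfies
\begin{equation}\label{almost}
|U\circ F^j-U-j\alpha|\le10\qquad\text{for }0\le j\le n,
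\end{equation}
and such that the periodic line $\Gamma_t=\{U=t\}$ is smooth for every integer $t$.
\end{lemma}

\begin{proof}
By Lemma~\ref{MZ1}, there is $N$ with $|K_N|_x\le2N/n$. Put $\varphi_0=\frac1N\sum_{i=0}^{N-1}x\circ F^i$. Then $\varphi_0-x$ is $\Z^2$-periodic, and $\varphi_0\circ F-\varphi_0=x\circ\Delta_N/N$ is within $2/n$ of $\alpha$. Choose a smooth function $\varphi$ with $\varphi-x$ periodic and $|\varphi-\varphi_0|\le1/2$. Then
\[
|\varphi\circ F^j-\varphi-j\alpha|\le3\qquad\text{for }0\le j\le n .
\]
After adding a constant to $\varphi$, we may assume that $0$ is a regular value.

The map $\T^2\to\R/\Z$ induced by $\varphi$ is not null-homotopic. So the preimage of $0$, which is a finite union of disjoint smooth simple loops, has an essential component. As $\varphi$ is constant on each lift of this loop, its homology class is $\pm e_2$. Let $\Gamma$ be the lift on which $\varphi=0$. It is a simple periodic line. Let $H$ be given by Lemma~\ref{straight}, so that $\Gamma_i=\Gamma+ie_1$ for $i\in\Z$.

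The line $F^j(\Gamma)$ can meet $\Gamma_i$ only if $|i-j\alpha|\le3$. So the interval $U(F^j(\Gamma))$ contains at most $7$ integers and has length at most $8$. If $0\le U(z)\le1$, then $F^j(z)$ lies between $F^j(\Gamma)$ and $F^j(\Gamma)+e_1$, and $U(F^j(z))$ lies in a fixed interval of length $9$. Hence the range of the periodic function $U\circ F^j-U$ is an interval of length at most $10$. This interval contains $j\alpha$, by Lemma~\ref{MZ1} applied to $HFH^{-1}$.
\end{proof}

The function $\chi=x-U$ is continuous and $\Z^2$-periodic. Let $\chi^+$ and $\chi^-$ be its maximum and minimum, and put $R=\chi^+-\chi^-$. By~\eqref{almost}, we have $s_k(x)\le2R+20$, so $R>1000$. By~\eqref{drift} and~\eqref{almost},
\begin{equation}\label{chimove}
|\chi\circ F^j-\chi|\le s_j(x)+10\qquad\text{for }0\le j\le n .
\end{equation}
If $\gamma$ is a periodic line on which $|U-t|\le d$, then
\begin{equation}\label{tips}
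\big|\max_\gamma x-(t+\chi^+)\big|\le d+1,\qquad\big|\min_\gamma x-(t+\chi^-)\big|\le d+1 .
\end{equation}
Indeed, $x\le t+d+\chi^+$ on $\gamma$. Conversely, there is $z$ with $\chi(z)=\chi^+$ and $t-d-1\le U(z)<t-d$. This point is on the left of $\gamma$, so $\gamma$ meets the horizontal ray going right from $z$. The second inequality is symmetric.

Thus all almost invariant lines are wide. Their extreme parts lie in the disjoint $\Z^2$-invariant sets
\[
E^+=\{\chi\ge\chi^+-100\},\qquad E^-=\{\chi\le\chi^-+100\}.
\]
The next lemma says that these parts are not tall. Put $T=s_k(y)$ and $V=3T+3$.

\begin{lemma}\label{flat}
Every arc of width at most $98$ contained in $E^+$, or in $E^-$, has height at most $V$.
\end{lemma}

\begin{proof}
The two cases are symmetric. Suppose that $A\subset E^+$ is an arc with $|A|_x\le98$ and $|A|_y>V$. Let $B$ be a subarc of $\Gamma_0$ of width exactly $99$, starting at a leftmost point. By~\eqref{tips}, such an arc exists and lies in $E^-$. So $A$ misses all integer translates of $B$, and Lemma~\ref{cross} gives $|B|_y>3T+2$.

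Let $i\le k$ be the least integer with $|K_i|_x>500$, and put $G=F^i$. As $s_1(x)\le1$, we have $s_i(x)\le501$. By~\eqref{chimove}, $G(E^+)$ is disjoint from $E^-$. Note also that $G$ changes the height of any set by at most $T$.

Let $A'\subset A$ be a subarc of height $2T+1$. Then $T+1\le|G(A')|_y\le3T+1$, and $G(A')$ misses all integer translates of $B$. By Lemma~\ref{cross}, $|G(A')|_x<100$. So the oscillation of $x\circ\Delta_i$ on the closed set $\widehat A=A'+\Z^2$ is at most $198$.

Now take $z\notin\widehat A$. Since $|A'|_y\ge1$, the horizontal ray going right from $z$ first meets $\widehat A$ at a point $z'$ with $\|z-z'\|\le1$. If $\tau$ is a closed subsegment of $[z,z')$, then $G(\tau)$ has height at most $T$ and misses all integer translates of $G(A')$. By Lemma~\ref{cross} again, $|G(\tau)|_x<101$. Hence $x\circ\Delta_i$ takes values at $z$ and $z'$ which differ by at most $102$. Altogether, $|K_i|_x\le198+2\cdot102<500$, a contradiction.
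\end{proof}

\subsection{Twisting in a Strip with Interlocked Sides}
Put $t_-=20-\chi^+$ and $t_+=-20-\chi^-$, so that $t_+-t_-=R-40$. For $0\le j\le n$, consider the closed strips
\[
S_0=\{t_-\le U\le t_+\},\qquad S_j=F^j(S_0).
\]
Let $\gamma_j^-$ and $\gamma_j^+$ be the left and right boundary lines of $S_j$. By~\eqref{almost}, we have $|U-j\alpha-t_\pm|\le10$ on $\gamma_j^\pm$. This has three consequences. First,
\begin{equation}\label{inside}
\{t_-+10<U-j\alpha<t_+-10\}\subset\operatorname{int}S_j .
\end{equation}
Second, by~\eqref{tips}, the two boundary lines interlock:
\begin{equation}\label{interlock}
\begin{gathered}
9\le\max_{\gamma_j^-}x_j\le31,\qquad\min_{\gamma_j^-}x_j<-50,\\
-31\le\min_{\gamma_j^+}x_j\le-9,\qquad\max_{\gamma_j^+}x_j>50 .
\end{gathered}
\end{equation}
Third,
\begin{equation}\label{inE}
\gamma_j^-\cap\{x_j\ge-50\}\subset E^+,\qquad\gamma_j^+\cap\{x_j\le50\}\subset E^- .
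\end{equation}

A \emph{cross-cut} of $S_j$ is an arc $\sigma\subset S_j$ which joins $\gamma_j^-$ to $\gamma_j^+$, meets them only at its endpoints, and is disjoint from $\sigma+ie_2$ for all integers $i\ne0$. It separates $S_j$ into two parts, and we say that the part containing $\sigma+e_2$ is above $\sigma$. For $z\in S_j$, let $h_\sigma(z)$ be the largest integer $i$ such that $z$ is on or above $\sigma+ie_2$.

Two properties of these functions will be used. If $j+i\le n$, then $F^i(\sigma)$ is a cross-cut of $S_{j+i}$, and $h_{F^i(\sigma)}\circ F^i=h_\sigma$. If a cross-cut $\sigma'$ of $S_j$ misses all the arcs $\sigma+ie_2$, then it lies between two consecutive ones, and so $h_\sigma-h_{\sigma'}$ has oscillation at most $1$.

By~\eqref{interlock}, the straight line $\{x_j=0\}$ meets both $\gamma_j^-$ and $\gamma_j^+$. A shortest segment of this line joining them has length less than $1$, and is a cross-cut. Translate it into $\{0\le y\le2\}$, call it $\sigma_j$, and write $h_j=h_{\sigma_j}$. In the same way, there is a cross-cut $\sigma'_j$ of $S_j$ contained in $\{x_j=2\}$.

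\begin{lemma}\label{slow}
For $0\le j\le n$, the oscillation of $h_j\circ F^j-h_0$ on $S_0$ is at most $4n/m$.
\end{lemma}

\begin{proof}
Let $l\ge0$, $1\le i\le m$ and $l+i\le n$. By~\eqref{drift}, the cross-cut $F^i(\sigma_l)$ lies in $\{|x_{l+i}|\le1\}$. So $\sigma'_{l+i}$ misses all vertical translates of both $F^i(\sigma_l)$ and $\sigma_{l+i}$. It follows that $h_{l+i}\circ F^i-h_l$ has oscillation at most $2$ on $S_l$. We add up $\lceil j/m\rceil\le2n/m$ such estimates.
\end{proof}

The function $h_j$ need not be close to $y$ everywhere, because $S_j$ may have deep pockets. It is close to $y$ on the following sets.

\begin{lemma}\label{compare}
Let $\Sigma$ be a path connected subset of $\operatorname{int}S_j\cap\{|x_j|\le50\}$ with $\Sigma+e_2=\Sigma$. Then $|h_j-y|\le2V+5$ on $\Sigma$.
\end{lemma}

\begin{proof}
From one endpoint of $\sigma_j$, follow $\gamma_j^-$ until it first reaches $\{x_j=-50\}$. From the other endpoint, follow $\gamma_j^+$ until it first reaches $\{x_j=50\}$. By~\eqref{interlock},~\eqref{inE} and Lemma~\ref{flat}, each of these two arcs has height at most $V$. Together with $\sigma_j$ they form a path $B$ with $x_j(B)=[-50,50]$ and $|B|_y\le2V+1$.

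Let $z\in\Sigma$. The set $\Sigma$ has points above and below $\sigma_j$, so it contains a path from $z$ to $\sigma_j$. Stop this path when it first meets one of the arcs $\sigma_j+ie_2$. Then $i$ equals $h_j(z)$ or $h_j(z)+1$. Before that moment, the path misses all vertical translates of $B$. By Lemma~\ref{cross}, its height is at most $2V+2$. Its endpoint satisfies $i\le y\le i+2$, and the lemma follows.
\end{proof}

\subsection{A Core Line and End of Proof}
To stay out of the pockets, we build a line that runs along the middle of the strip.

\begin{lemma}\label{core}
There is a simple periodic line $c$, whose periods have height at most $3V$, on which $|x|\le41$ and $t_-+20\le U\le t_+-20$.
\end{lemma}

\begin{proof}
Choose an integer $t\in[t_-+20,t_-+21]$. Choose $p\in[-41,-40]$ such that the straight line $\ell=\{x=p\}$ is transverse to the smooth line $\Gamma_t$. On $\Gamma_t$ we have $x\le t+\chi^+\le41$, and by~\eqref{tips} the line $\Gamma_t$ has points on both sides of $\ell$. So the components of $\Gamma_t\cap\{x\ge p\}$ are arcs with endpoints on $\ell$, and there are finitely many of them up to vertical translation. They have width at most $82$, and $\chi=x-t\ge\chi^+-82$ on them. By Lemma~\ref{flat}, their heights are at most $V$.

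Each of these arcs, together with a segment of $\ell$ which we call its base, bounds a closed disk. Any two such disks are nested or disjoint. Let $c$ be the periodic line obtained from $\ell$ by replacing the base of each maximal disk with the corresponding arc. We may parametrize $c$ by the $y$-coordinate $s$ of $\ell$, in such a way that $c(s+1)=c(s)+e_2$ and $|y(c(s))-s|\le V$. So the periods of $c$ have height at most $2V+1\le3V$.

The right side of $c$ is disjoint from $\Gamma_t$, so $U>t$ there. Hence $U\ge t$ and $x\ge p$ on $c$, and at each point of $c$ one of these is an equality. In other words, $\min\{x-p,U-t\}=0$ on $c$. This function increases by $1$ under the translation by $e_1$, so $c$ is simple. Finally, $|x|\le41$ on $c$, and $U\le t_+-20$ both on $\Gamma_t$ and on $\ell$, where $U\le p-\chi^-$.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{twist}]
Apply Lemma~\ref{straight} to $c$. We obtain $H'\in\mathcal H$ such that, with $X=x\circ H'$,
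\begin{equation}\label{near}
c=\{X=0\},\qquad|X-x|\le42,\qquad|y\circ H'-y|\le18V .
\end{equation}
For $0\le j\le n$, consider the strip $\Sigma_j=\{|X-j\alpha|\le6\}$. It lies in $\{|x_j|\le48\}$. It also lies between two lines of the form $c+ie_1$ with $|i-j\alpha|\le7$. On these lines, and hence between them, $t_-+13\le U-j\alpha\le t_+-13$. By~\eqref{inside}, $\Sigma_j\subset\operatorname{int}S_j$, so Lemma~\ref{compare} applies to $\Sigma_j$. Combining it with Lemma~\ref{slow}, we find that
\begin{equation}\label{chord}
|y(\Delta_j(z_1))-y(\Delta_j(z_0))|\le4n/m+8V+20
\qquad\text{for }z_0,z_1\in\Sigma_0\cap F^{-j}(\Sigma_j).
\end{equation}

It remains to find suitable points $z_0,z_1$. Let $\Delta'_j$ and $K'_j$ be the displacement and its convex hull for the conjugate map $H'FH'^{-1}$. By~\eqref{near}, the vectors $\Delta'_j(H'(z))$ and $\Delta_j(z)$ differ by at most $84$ horizontally and $36V$ vertically. So, given $w$ as in the proposition, there is $w'\in K'_j-jr$ with $|x(w')|\le85$ and $|y(w')-y(w)|\le36V$.

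The convex set $K'_j$ contains $jr$, and therefore also $jr+w'/85$. By the consequence of Lemma~\ref{MZ2} noted in Section 2, there are $z_0,z_1$ such that $\Delta'_j(H'(z_0))$ and $\Delta'_j(H'(z_1))$ are within distance $3$ of these two points, respectively. After integer translations, we may assume that $0\le X(z_i)\le1$ for $i=0,1$. Then $|X(F^j(z_i))-j\alpha|\le5$, so~\eqref{chord} applies and gives
\[
|y(w')|/85\le6+72V+(4n/m+8V+20).
\]
Since $V=3s_k(y)+3$ and $n/m\ge1$, we conclude that $|y(w)|\le10^5(n/m+s_k(y))$.
\end{proof}

\section{Pseudo-rotations with Almost Diffusive Spreading}

The idea of the construction is that two perpendicular shears of amplitude $M$ spread points over a square of side comparable to $M$, while their composition has Lipschitz constant of order only $M^2$.

\begin{proof}[Proof of Theorem~\ref{sharp}]
Denote by $R_\theta$ the translation by $\theta$. We construct maps $F_i=H_iR_{\theta_i}H_i^{-1}$, where $H_i\in\mathcal H$ is a smooth area-preserving diffeomorphism and $q_i\theta_i\in\Z^2$ for a positive integer $q_i$. Start with $H_0=\mathrm{Id}$, $\theta_0=0$ and $q_0=1$.

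Given stage $i$, write $q=q_i$ and $D=\sup\|H_i-\mathrm{Id}\|$. Choose a multiple $N$ of $q$ with $32q^2\operatorname{Lip}(H_i)/N\le2^{-i-1}$. Then choose an integer $M\ge2D+3$ so large that $n=n_i=NM^2$ satisfies $\varepsilon_n\le N^{-1/2}$. Let $G=A\circ B$, where
\[
A(x,y)=(x+M\cos2\pi qy,\ y),\qquad B(x,y)=(x,\ y+M\cos2\pi qx),
\]
and define
\[
H_{i+1}=H_iG,\qquad\theta_{i+1}=\theta_i+\frac{e_1}{2qn},\qquad q_{i+1}=2qn .
\]
The map $G$ commutes with $R_{\theta_i}$, so $F_i=H_{i+1}R_{\theta_i}H_{i+1}^{-1}$. Also $\operatorname{Lip}(G)\le64q^2M^2$. Hence, for $|j|\le q_i$,
\[
\sup\|F_{i+1}^j-F_i^j\|\le\operatorname{Lip}(H_i)\cdot64q^2M^2\cdot\frac{|j|}{2qn}\le2^{-i-1}.
\]
So the maps $F_i$ and their inverses converge uniformly. The limit $F\in\mathcal H$ preserves area, and $\sup\|F^j-F_i^j\|\le1$ for $|j|\le q_i$. Since $F_i^{q_i}$ is the translation by $q_i\theta_i$, the set $\rho(F)$ lies within $1/q_i$ of $\theta_i$ for every $i$. Thus it is a single point $r$. In the notation of stage $i$, we have $\|nr-n\theta_i\|\le n/q_{i+1}+1/(2q)\le1$.

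We now estimate $K_n$ for $n=n_i$. As $n\theta_i\in\Z^2$, the displacement of $F_{i+1}^n$ at $H_{i+1}(z)$ is within $2D$ of
\[
n\theta_i+G\big(z+\tfrac1{2q}e_1\big)-G(z).
\]
Write $z=(x,y)$ and $t=-2M\cos2\pi qx$, so that $B(z+\frac1{2q}e_1)-B(z)=(\frac1{2q},t)$. Choose $x$ such that $t=\pm(2M-\frac1{2q})$. Then $qt$ is a half-integer, and
\[
G\big(z+\tfrac1{2q}e_1\big)-G(z)=\big(\tfrac1{2q}-2M\cos2\pi qy',\ t\big),
\]
where $y'$ is the second coordinate of $B(z)$. By varying $y$, we can make the cosine equal to $1$ or to $-1$. Since $n\le q_{i+1}$, it follows that $K_n$ has a point within distance $2D+3$ of each of the four points $nr+(\pm2M,\pm2M)$. Being convex, $K_n$ contains the disk centered at $nr$ of radius
\[
2M-2D-3\ge M=\sqrt{n/N}\ge\varepsilon_n\sqrt n .
\]
This holds for every $n=n_i$, and $n_i\to\infty$.
\end{proof}

\end{document}
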